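\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,enumerate,amssymb,tikz}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand\poi{\mathbb{N}}
\newcommand\cC{\mathcal{C}}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\STAB}{STAB}

\title{Stable sets are hard to find in layered-wheel-like graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Graphs of bounded clique number that exclude a wall and a complete bipartite graph as induced minors can have large treewidth. Such graphs are called \emph{layered-wheel-like}. A main reason for studying them has been the expectation that they are no obstacle to efficient algorithms, in particular for the \textsc{Stable Set} problem.

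We show that this expectation fails. \textsc{Stable Set} is \textsf{NP}-complete under quasi-polynomial reductions on graphs that exclude a fixed wall and a fixed complete bipartite graph as induced minors. This holds even if the girth is arbitrarily large, the vertices of degree at least four are arbitrarily far apart, and all outerstring induced subgraphs have bounded treewidth. The reduction cannot be made polynomial unless $3$-\textsc{Sat} is solvable in time $2^{N^{o(1)}}$. We also prove, unconditionally, that the stable set polytopes of these graphs can have extension complexity $2^{2^{\Omega(\sqrt{\log n})}}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and the main result}

All graphs are finite and simple. An \emph{induced minor} of a graph is obtained from it by deleting vertices and contracting edges. We write $\tw(G)$ for the treewidth of $G$, $\alpha(G)$ for the largest size of a stable set in $G$, and $W_{t\times t}$ for the $(t\times t)$-wall, which has maximum degree three and treewidth $t$. The \textsc{Stable Set} problem asks, given $G$ and $k$, whether $\alpha(G)\ge k$.

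By the Grid Theorem \cite{RS}, excluding a wall as a minor bounds the treewidth, and so makes \textsc{Stable Set} solvable in polynomial time. Much recent work seeks an induced counterpart of both conclusions. Let $\cC_t^*$ be the class of graphs with no clique of size $t$ and with neither $W_{t\times t}$ nor $K_{t,t}$ as an induced minor. For large $t$ this class has unbounded treewidth, as the layered wheels of Sintiari and Trotignon show \cite{ST}; see also \cite{ABBT}. Chudnovsky, Fischer, Hajebi, Spirkl and Walczak \cite{CFHSW} call its members of large treewidth \emph{layered-wheel-like}. They identify these as the obstructions to bounded treewidth that remain to be understood, and they give a simple construction of them.

Layered wheels have so far appeared harmless for algorithms. The graphs of \cite{CFHSW,ST} have treewidth logarithmic in their number of vertices, and so do all even-hole-free graphs of bounded clique number \cite{TW15}. The following conjecture would give a quasi-polynomial algorithm for \textsc{Stable Set} on all of $\cC_t^*$.

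\begin{conjecture}[\cite{TI5}, see {\cite[Conjecture 1.1]{CCFL}}]\label{conj}
For every\/ $t\in\poi$ there exists\/ $d\in\poi$ such that the\/ $n$-vertex graphs in\/ $\cC_t^*$ have treewidth\/ $O(\log^d n)$.
\end{conjecture}

A weaker bound is known (see \cite{TI9} for related work with no restriction on cliques).

\begin{theorem}[Chudnovsky, Codsi, Fischer, Lokshtanov \cite{CCFL}]\label{subpoly}
For every\/ $t\in\poi$ there exist\/ $c,\varepsilon>0$ such that every\/ $n$-vertex graph in\/ $\cC_t^*$ has treewidth at most\/ $2^{c\log^{1-\varepsilon}n}$.
\end{theorem}

On the algorithmic side, Dallard, Milani\v{c} and \v{S}torgel \cite{DMS} asked, and Gartland and Lokshtanov \cite{Gartland} conjectured, that excluding a planar induced minor alone makes \textsc{Stable Set} polynomial. Bonnet and Chang \cite{BC} recently proved that the problem is \textsf{NP}-hard on graphs excluding the $5\times5$ grid as an induced minor; see also \cite{CMPR}. Their theorem is the closest earlier result to ours. It does not apply to $\cC_t^*$, where Theorem~\ref{subpoly} gives an algorithm with running time $2^{n^{o(1)}}$ and so makes \textsf{NP}-hardness implausible.

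We show that the problem is intractable on $\cC_t^*$ nevertheless. Moreover, the hard instances obey all the restrictions that were achieved by the construction of \cite{CFHSW}.

\begin{theorem}\label{main}
There exist\/ $t_0,L\in\poi$ such that for every\/ $g\in\poi$ the following holds. Given a\/ $3$-CNF formula\/ $\varphi$ of size\/ $N$, one can compute in time\/ $2^{O(\log^2N)}$ a graph\/ $G$ and an integer\/ $k$ with these properties.
\begin{enumerate}[{\rm (i)}]
\item $\alpha(G)\ge k$ if and only if\/ $\varphi$ is satisfiable.
\item Neither\/ $W_{t_0\times t_0}$ nor\/ $K_{t_0,t_0}$ is an induced minor of\/ $G$.
\item Every two vertices of degree at least four are at distance at least\/ $g$ in\/ $G$.
\item The girth of\/ $G$ is at least\/ $g$.
\item Every outerstring induced subgraph of\/ $G$ has treewidth at most\/ $L$.
\end{enumerate}
\end{theorem}

Together with Theorem~\ref{subpoly}, this places the problem strictly between polynomial time and \textsf{NP}-hardness, under a weak hypothesis.

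\begin{corollary}\label{cor}
The following hold for every sufficiently large\/ $t$.
\begin{enumerate}[{\rm (i)}]
\item If\/ \textsc{Stable Set} has a quasi-polynomial algorithm on\/ $\cC_t^*$, then so does every problem in\/ $\mathsf{NP}$.
\item Suppose that\/ $3$-\textsc{Sat} is not solvable in time\/ $2^{N^{o(1)}}$. Then\/ \textsc{Stable Set} on\/ $\cC_t^*$ is not solvable in time\/ $2^{2^{o(\sqrt{\log n})}}$, and it is not\/ $\mathsf{NP}$-hard.
\end{enumerate}
\end{corollary}

There is also an unconditional version. The \emph{stable set polytope} $\STAB(G)$ is the convex hull of the incidence vectors of the stable sets of $G$. The \emph{extension complexity} of a polytope $P$ is the least number of facets of a polytope that has $P$ as an affine image.

\begin{theorem}\label{xc}
For every\/ $g\in\poi$ and for infinitely many\/ $n$, there is an\/ $n$-vertex graph\/ $G$ satisfying {\rm (ii)--(v)} of Theorem~\ref{main} such that\/ $\STAB(G)$ has extension complexity\/ $2^{2^{\Omega(\sqrt{\log n})}}$.
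\end{theorem}

The extension complexity of $\STAB(G)$ is at most $2^{O(\tw(G)+1)}n$ \cite{KK}, so these graphs also violate Conjecture~\ref{conj}. Large treewidth by itself would not give our results, however. In layered wheels the treewidth comes from many parallel paths, and bicliques are avoided because some vertices have a neighbor on all the paths beneath them. Once such a vertex is in the stable set, those paths carry no information past it.

We overcome this with a gadget, called a \emph{cable}, that carries $m$ independent bits although no induced subgraph of small degree connects its two ends by many paths. The bits leave the cable one at a time. When bit $i$ leaves, all $m$ bits travel along one of two routes, and the value of bit $i$ decides which. A path that uses the $i$th exit must contain a vertex blocking the first route and a vertex blocking the second. A stable set only ever needs to block one of them.

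Several ingredients are borrowed. Vertices with one neighbor on each of many parallel paths go back to Pohoata \cite{Pohoata} and Davies \cite{Davies}. Placing smaller copies of the construction between such vertices is the principle behind layered wheels, and we follow \cite{CFHSW} in excluding bicliques through wide thetas. The shape of our recursion was suggested by the proof of Theorem~\ref{subpoly}, and the use of shortcuts that block other paths by a reduction of Bienstock \cite{Bienstock}.

\subsection{Definitions and notation}

Let $\poi$ be the set of positive integers, and let $[m]=\{1,\dots,m\}$. A graph is \emph{subcubic} if its maximum degree is at most three. An edge \emph{leaves} a vertex set $S$ if exactly one of its ends is in $S$. Two disjoint vertex sets are \emph{anticomplete} if no edge joins them.

A \emph{wide theta of width $w$} consists of two non-adjacent vertices, its \emph{ends}, and $w$ induced paths between them with pairwise anticomplete interiors. A \emph{theta} is a wide theta of width three. An \emph{outerstring graph} is an intersection graph of curves in a half-plane, each with an endpoint on the boundary line.

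A \emph{weight function} on a graph $J$ is a map $w\colon V(J)\to[0,1]$ with total weight one. A set $S\subseteq V(J)$ is a \emph{$w$-balanced separator} if each component of $J\setminus S$ has weight at most $\frac12$.

\section{The main construction}\label{sec:construction}

We first build a formula and then turn it into a graph. In this section, a \emph{formula} is a conjunction of clauses, each on two or three distinct variables. We write $a\to b$ for $\neg a\vee b$, and $a\to b\vee c$ for $\neg a\vee b\vee c$.

The \emph{graph of a formula} is the following variant of the classical construction \cite{Karp}. Each variable $v$ gives two adjacent vertices $v^0$ and $v^1$. The \emph{falsifier} of the literal $v$ is $v^0$, and that of $\neg v$ is $v^1$. A clause with two literals gives an edge between their falsifiers; thus $a\to b$ gives the edge $a^1b^0$. A clause with three literals gives a new triangle, joined by a matching to the three falsifiers. We use the same name for a formula and its graph.

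For each $\lambda\ge0$ we shall define a formula called the \emph{cable of level $\lambda$}, and for each $\lambda\ge1$ a formula called the \emph{guard of level $\lambda$}. If $\Lambda$ is either of these, it has \emph{input variables} $p_j(\Lambda)$ and \emph{output variables} $q_j(\Lambda)$ for $j\in[2^\lambda]$. To \emph{join} a guard $\Gamma$ to a guard $\Gamma'$ of the same level \emph{by a row} $r$ is to add new variables $r_j$ and the clauses
\[
q_j(\Gamma)\to r_j,\qquad r_j\to p_j(\Gamma')\qquad(j\in[2^\lambda]).
\]

\begin{construction}\label{cable}
The cable of level $0$ has an input variable $p$, an output variable $q$, and the clause $p\to q$. Now let $\lambda\ge1$ and $m=2^\lambda$.

The guard of level $\lambda$ is the disjoint union of two cables of level $\lambda-1$. Its inputs are those of the first cable followed by those of the second, and likewise for its outputs.

The cable of level $\lambda$ is built from disjoint guards of level $\lambda$. Take guards $M_0,\dots,M_m$ and $E$. The inputs of the cable are those of $M_0$, and its outputs are those of $E$. For each $i\in[m]$ add \emph{stage $i$}, which has its own copies of the following (see Figure~\ref{fig}):
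\begin{itemize}
\item guards $X$ and $X'$, with $X$ joined to $X'$ by a row $x$;
\item guards $Y_0,\dots,Y_{2m}$, with $Y_{h-1}$ joined to $Y_h$ by a row $y_h$ for each $h\in[2m]$;
\item variables $u_1,\dots,u_{2m}$ and $f$.
\end{itemize}
The remaining clauses of stage $i$, for $j\in[m]$ and $h\in[2m]$, are:
\begin{enumerate}[{\rm (a)}]
\item $q_j(M_{i-1})\to u_j\vee p_j(Y_0)$ if $j\ne i$, and $q_i(M_{i-1})\to u_i$;
\item $u_j\to p_j(X)$, \ $q_j(X')\to u_{m+j}$, \ $u_{m+j}\to p_j(M_i)$, and $q_j(Y_{2m})\to p_j(M_i)$;
\item $x_j\to f$ and $\neg u_h\vee\neg y_{h,j}$;
\item $f\to p_i(E)$.
\end{enumerate}
\end{construction}

\begin{figure}[t]
\centering
\begin{tikzpicture}[>=stealth,gd/.style={draw,minimum height=7mm,minimum width=8mm},every node/.append style={font=\small}]
\node[gd] (A) at (0,1) {$M_{i-1}$};
\node[gd] (Z) at (13,1) {$M_i$};
\node (U) at (2.6,2) {$u_1,\dots,u_m$};
\node[gd] (X) at (5,2) {$X$};
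\node (x) at (6.5,2) {$x$};
\node[gd] (XX) at (8,2) {$X'$};
\node (UU) at (10.5,2) {$u_{m+1},\dots,u_{2m}$};
\node[gd] (Y0) at (2,0) {$Y_0$};
\node (y1) at (3.5,0) {$y_1$};
\node[gd] (Y1) at (5,0) {$Y_1$};
\node (d) at (7.2,0) {$\cdots$};
\node (y2) at (9.4,0) {$y_{2m}$};
\node[gd] (Y2) at (11,0) {$Y_{2m}$};
\node (f) at (6.5,3.3) {$f$};
\node (E) at (9,3.3) {$p_i(E)$};
\foreach \s/\t in {A/U,U/X,X/x,x/XX,XX/UU,UU/Z,A/Y0,Y0/y1,y1/Y1,Y1/d,d/y2,y2/Y2,Y2/Z}
  \draw[->,very thick] (\s)--(\t);
\draw[->] (f)--(E);
\draw[dashed] (f)--(x);
\draw[dashed] (U)--(y1);
\draw[dashed] (UU)--(y2);
\end{tikzpicture}
\caption{Stage $i$. Boxes are guards, thick arrows stand for $m$ parallel lines, and dashed lines stand for spokes.}\label{fig}
\end{figure}

The edges $f^0x_j^1$ and $u_h^1y_{h,j}^1$ given by (c) are called \emph{spokes}, and the vertices $f^0$ and $u_h^1$ are \emph{hubs of level $\lambda$}. Each hub is joined by spokes to a single row, and is incident with at most two other edges.

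A formula is \emph{sorted} if its clauses are listed so that some initial clauses (possibly none) have only positive literals, and the remaining ones (at least one) have only negative literals.

\begin{construction}\label{whole}
Let $g\ge2$, and let $\psi$ be a sorted formula with clauses $C_1,\dots,C_s$ and variables $z_1,\dots,z_{2^\ell}$, where $\ell\ge1$. Take disjoint guards $\Gamma_0,\dots,\Gamma_s$ of level $\ell$. For each $i\in[s]$, join $\Gamma_{i-1}$ to $\Gamma_i$ by a row $r_i$, and add the clause $C_i$ with each $z_j$ replaced by $r_{i,j}$. Call the resulting formula $\Psi$ and its graph $B$. Let $G$ be obtained from $B$ by subdividing $2g$ times every edge that is not a spoke.
\end{construction}

We keep this notation for the rest of the paper. From now on, cables and guards are the copies that occur in $B$, at any depth of the recursion.

For a cable or guard $\Lambda$, its \emph{$j$th input port} is $p_j(\Lambda)^0$ and its \emph{$j$th output port} is $q_j(\Lambda)^1$. Clauses outside $\Lambda$ use only its inputs, positively, and its outputs, negatively. Hence every edge leaving $V(\Lambda)$ is incident with a port of $\Lambda$. Each port is incident with exactly one edge of $\Lambda$, which we call its \emph{inner edge}.

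\begin{lemma}\label{props}
The following hold.
\begin{enumerate}[{\rm (i)}]
\item Every vertex of degree at least four in\/ $G$ is a hub.
\item If\/ $a$ is a hub and\/ $c\in V(B)\setminus\{a\}$ is not joined to\/ $a$ by a spoke, then\/ $a$ and\/ $c$ are at distance more than\/ $2g$ in\/ $G$. This applies whenever\/ $c$ is another hub.
\item The girth of\/ $G$ is more than\/ $2g$.
\item $|V(G)|\le gs\cdot2^{O(\ell^2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A port has its inner edge and at most two others. A vertex of a row has two edges, and at most one more coming from (c) or from some $C_i$. The vertices of clause triangles have degree three, and $u_h^0$ and $f^1$ have degree two. This proves (i). The spokes form vertex-disjoint stars centered at the hubs. So every path of $B$ from $a$ to $c$, and every cycle of $B$, has an edge that is not a spoke. This proves (ii) and (iii).

Let $n_\lambda$ be the number of vertices of the cable of level $\lambda$. With $m=2^\lambda$, this cable consists of $2(m+1)^2$ guards and $O(m^3)$ other vertices. Thus $n_\lambda\le2^{O(\lambda)}n_{\lambda-1}$, and so $n_\lambda\le 2^{O(\lambda^2)}$ for $\lambda\ge1$. Since no two hubs are adjacent, $|E(B)|\le3|V(B)|$, and (iv) follows.
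\end{proof}

\section{Stable sets in the construction}

We first check that cables transmit their inputs.

\begin{lemma}\label{transmit}
Let\/ $\Lambda$ be a cable or a guard of level\/ $\lambda$, and let\/ $m=2^\lambda$.
\begin{enumerate}[{\rm (i)}]
\item Every satisfying assignment of\/ $\Lambda$ has\/ $p_j(\Lambda)\le q_j(\Lambda)$ for all\/ $j\in[m]$.
\item For every\/ $a\in\{0,1\}^m$, some satisfying assignment of\/ $\Lambda$ has\/ $p_j(\Lambda)=q_j(\Lambda)=a_j$ for all\/ $j\in[m]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\lambda$. Both statements are clear at level $0$, and they pass from cables of level $\lambda-1$ to guards of level $\lambda$. Let $\Lambda$ be a cable of level $\lambda\ge1$.

Consider a satisfying assignment, and suppose that $q_j(M_{i-1})=1$. By (a), either $u_j=1$ or $p_j(Y_0)=1$ in stage $i$. In the first case $x_j=u_{m+j}=1$, and in the second $q_j(Y_{2m})=1$. In both cases $p_j(M_i)=1$, and so $q_j(M_i)=1$. If $j=i$, then the first case holds, so $f=1$ by (c) and $p_j(E)=1$ by (d). It follows that $p_j(M_0)=1$ implies $q_j(E)=1$. This proves (i).

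Say that a guard \emph{carries} $a$ if it is assigned as in (ii), and that a row carries $a$ if its $j$th variable equals $a_j$ for all $j$. Let $M_0,\dots,M_m$ and $E$ carry $a$. In stage $i$ set $f=a_i$, and continue as follows.
\begin{itemize}
\item If $a_i=1$, let $X$, $x$ and $X'$ carry $a$, set $u_j=u_{m+j}=a_j$ for all $j$, and let all the guards $Y_h$ and rows $y_h$ carry the zero vector.
\item If $a_i=0$, let $X$, $x$ and $X'$ carry the zero vector, set $u_h=0$ for all $h$, and let all the guards $Y_h$ and rows $y_h$ carry $a$.
\end{itemize}
In both cases the row clauses and (a), (b) and (d) hold. The clauses (c) hold in the first case because $f=1$ and all $y_{h,j}=0$, and in the second because all $x_j=0$ and all $u_h=0$. This proves (ii).
\end{proof}

\begin{lemma}\label{project}
Let\/ $C_d$ be the first negative clause of\/ $\psi$. The vectors taken by the row\/ $r_d$ in satisfying assignments of\/ $\Psi$ are exactly the satisfying assignments of\/ $\psi$.
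\end{lemma}

\begin{proof}
If $a$ satisfies $\psi$, let all the guards $\Gamma_i$ and rows $r_i$ carry $a$; this satisfies $\Psi$. Conversely, in a satisfying assignment of $\Psi$ we have $r_1\le\dots\le r_s$ coordinatewise by Lemma~\ref{transmit}, and $r_i$ satisfies $C_i$. If $i<d$, then $C_i$ is positive and $r_d\ge r_i$. If $i\ge d$, then $C_i$ is negative and $r_d\le r_i$. In both cases $r_d$ satisfies $C_i$.
\end{proof}

Let $k_0$ be the number of variables of $\Psi$ plus its number of clauses with three literals. Let $e$ be the number of edges of $B$ that are not spokes.

\begin{lemma}\label{alpha}
We have\/ $\alpha(G)\ge k_0+ge$ if and only if\/ $\psi$ is satisfiable.
\end{lemma}

\begin{proof}
The edges $v^0v^1$ and the clause triangles partition $V(B)$ into $k_0$ cliques. A stable set of size $k_0$ meets each of them, and so it selects a value for each variable. The assignments obtained in this way are exactly those that select no clause's full set of falsifiers, that is, those satisfying $\Psi$. Subdividing an edge twice increases the stability number by exactly one \cite{Poljak}, so $\alpha(G)=\alpha(B)+ge$. Now apply Lemma~\ref{project}.
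\end{proof}

\section{No large wall}

This section proves the following.

\begin{lemma}\label{nowall}
There is an absolute constant\/ $h_0$ such that\/ $W_{h_0\times h_0}$ is not an induced minor of\/ $G$.
\end{lemma}

It is convenient to work in $B$. Call a subgraph $J$ of $B$ \emph{faithful} if it contains every spoke with both ends in $V(J)$. An induced subgraph $H$ of $G$ determines a subgraph $J(H)$ of $B$: its vertex set is $V(H)\cap V(B)$, and its edges are those whose corresponding path of $G$ lies in $H$. Since spokes are not subdivided, $J(H)$ is faithful.

The next lemma is the structural counterpart of Lemma~\ref{transmit}.

\begin{lemma}\label{cut}
Let\/ $J$ be a faithful subgraph of\/ $B$, and let\/ $K$ be a cable in which every hub is incident with at most three edges of\/ $J$. Then\/ $V(K)$ has a partition\/ $(K^-,K^+)$ such that the following hold.
\begin{enumerate}[{\rm (i)}]
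\item At most nine edges of\/ $J$ join\/ $K^-$ to\/ $K^+$.
\item If\/ $K$ has level\/ $0$, then\/ $K^-=\{p^0,p^1\}$. Otherwise\/ $V(M_0)\subseteq K^-$ and\/ $V(E)\subseteq K^+$.
\end{enumerate}
In particular, the input ports of\/ $K$ are in\/ $K^-$ and its output ports are in\/ $K^+$.
\end{lemma}

\begin{proof}
We may assume that $K$ has level $\lambda\ge1$; let $m=2^\lambda$. Call a stage of $K$ \emph{open} if $V(J)$ contains its hub $f^0$ and at least one of its hubs $u_h^1$, and \emph{closed} otherwise.

Suppose that stage $i$ is closed. If $f^0\notin V(J)$, let $D_i=\{f^1\}$. Otherwise no hub $u_h^1$ of this stage is in $V(J)$, and we let
\[
D_i=V(X)\cup V(X')\cup\{f^0,f^1\}\cup\{x_j^0,x_j^1,u_{m+j}^0\colon j\in[m]\}.
\]
In both cases, every edge of $B$ leaving $D_i$, other than the edge from $f^1$ to $E$, is incident with a hub that is not in $V(J)$. So every edge of $J$ leaving $D_i$ ends in $E$. If all stages are closed, we may therefore take $K^+=V(E)\cup D_1\cup\dots\cup D_m$.

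Now let stage $i$ be the first open stage. Among the indices $h$ with $u_h^1\in V(J)$ in this stage, choose one closest to $m+\frac12$. Let $K^+$ consist of $D_1,\dots,D_{i-1}$, the guards $E,M_i,\dots,M_m$, all stages after stage $i$, and the following parts of stage $i$:
\begin{itemize}
\item the guards $X'$ and $Y_h,\dots,Y_{2m}$;
\item both vertices of each of $f,u_{m+1},\dots,u_{2m}$, and of each $y_{h',j}$ with $h'>h$;
\item the vertices $x_j^1$ and $y_{h,j}^1$ for $j\in[m]$.
\end{itemize}
An edge of $J$ between $K^+$ and $K^-=V(K)\setminus K^+$ belongs to stage $i$. It is an edge $x_j^0x_j^1$, an edge $y_{h,j}^0y_{h,j}^1$, or a spoke at some hub $u_{h'}^1$.

Since $J$ is faithful, every vertex $x_j^1$ of $J$ is adjacent in $J$ to $f^0$. So there are at most three edges of the first kind. In the same way, using $u_h^1$, there are at most three of the second kind. For $h'\ne h$, the spokes at $u_{h'}^1$ cross the partition only if $h<h'\le m$ or $m<h'<h$, and then $u_{h'}^1\notin V(J)$ by the choice of $h$. So all edges of the third kind are incident with $u_h^1$, and there are at most three of them.
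\end{proof}

Suppose that such partitions have been fixed for the two cables $K_1,K_2$ of a guard $\Gamma$. We put $\Gamma^-=K_1^-\cup K_2^-$ and $\Gamma^+=K_1^+\cup K_2^+$. For a cable or guard $\Lambda$, the \emph{cut} of $\Lambda$ is the set of edges of $J$ between $\Lambda^-$ and $\Lambda^+$. Thus the cut of a guard has at most $18$ edges. An edge of $J$ that leaves $\Lambda^-$ is in the cut or leaves $\Lambda$ at an input port, and similarly for $\Lambda^+$ and output ports. If a row $r$ joins $\Gamma$ to $\Gamma'$, we write
\[
\langle r\rangle=\Gamma^+\cup\bigcup_j\{r_j^0,r_j^1\}\cup(\Gamma')^-.
\]

Using these cuts level by level would give a treewidth bound that grows with $\ell$. To avoid this, we cut all the guards that meet at a junction simultaneously, along the same intervals of indices. We need the following standard fact.

\begin{lemma}[see {\cite[Lemma 5.2]{CFHSW}}]\label{septw}
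If a graph has a\/ $w$-balanced separator of size at most\/ $c$ for every weight function\/ $w$, then its treewidth is at most\/ $2c$.
\end{lemma}

\begin{lemma}\label{subcubic}
Every faithful subcubic subgraph\/ $J$ of\/ $B$ has treewidth at most\/ $500$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{septw}, there is a weight function $w$ on $J$ with no $w$-balanced separator of size at most $250$. Give weight zero to the other vertices of $B$. Call $S\subseteq V(B)$ \emph{light} if $w(S)\le\frac12$, and let $\delta(S)$ be the number of edges of $J$ leaving $S$. Each single vertex $v$ is light, since otherwise $\{v\}$ would be a balanced separator, and $\delta(\{v\})\le3$.

\medskip
\noindent(1) \emph{If\/ $S_1,\dots,S_c$ are light and\/ $\delta(S_1)+\dots+\delta(S_c)\le250$, then\/ $S_1\cup\dots\cup S_c$ is light.}
\medskip

Delete from $J$ one end of each edge that leaves some $S_i$. Some remaining component $Q$ has weight more than $\frac12$. If $Q$ met a set $S_i$, it would be contained in $S_i$, which is light. So $Q$ is disjoint from the union. This proves (1).

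\medskip
Fix a partition as in Lemma~\ref{cut} for every cable. For a cable $K$ of positive level, with guards $M_0$ and $E$ as in Construction~\ref{cable}, define its \emph{interior} by
\[
\Int(K)=V(K)\setminus(M_0^-\cup E^+).
\]
Then $\delta(\Int(K))\le36$, and Lemma~\ref{cut}(ii) gives
\begin{equation}\tag{$*$}
K^-\subseteq\Int(K)\cup M_0^-,\qquad K^+\subseteq\Int(K)\cup E^+.
\end{equation}
A \emph{side} of a guard $\Gamma$ is one of the sets $\Gamma^-$ and $\Gamma^+$. The ports of $\Gamma^-$ are the input ports of $\Gamma$, and the ports of $\Gamma^+$ are its output ports.

\medskip
\noindent(2) \emph{Let\/ $\lambda\ge1$ and\/ $m=2^\lambda$, and assume that all cables of positive level less than\/ $\lambda$ have light interiors. Take at most three sides of guards of level\/ $\lambda$, and light sets\/ $Z_1,\dots,Z_m$ such that\/ $Z_j$ contains the\/ $j$th port of each of these sides. Assume that for every interval\/ $D\subseteq[m]$, at most\/ $36$ edges of\/ $J$ leave\/ $Z(D)=\bigcup_{j\in D}Z_j$, not counting the inner edges of these ports with index in\/ $D$. Then the union of\/ $Z([m])$ and the given sides is light.}
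\medskip

Call an interval \emph{dyadic} if it is obtained from $[m]$ by halving zero or more times. Let $\Gamma^\sigma$ be one of the given sides, and let $D\ne[m]$ be dyadic. By Construction~\ref{cable}, the ports of $\Gamma^\sigma$ with index in $D$ are precisely the input ports (if $\sigma=-$) or the output ports (if $\sigma=+$) of a cable $K_D$ of level $\log_2|D|$ inside $\Gamma$. Let $R(D)$ be the union of $Z(D)$ and the sets $K_D^\sigma$, one for each given side.

All ports of $K_D$ in $K_D^\sigma$ belong to $Z(D)$, and their inner edges are edges of $K_D$. So an edge of $J$ leaving $R(D)$ is one of the at most $36$ edges in the hypothesis, or is in the cut of one of the cables $K_D$. Hence $\delta(R(D))\le36+3\cdot9=63$.

We show by induction on $|D|$ that $R(D)$ is light. The set $R(\{j\})$ consists of $Z_j$ and at most three more vertices, and $\delta(Z_j)\le39$, so it is light by (1). Suppose that $D$ has halves $D_1$ and $D_2$. The cables $K_{D_1}$ and $K_{D_2}$ form the guard $M_0$ of $K_D$ if $\sigma=-$, and the guard $E$ of $K_D$ if $\sigma=+$. By $(*)$, the set $R(D)$ is therefore covered by $R(D_1)$, $R(D_2)$, and the at most three sets $\Int(K_D)$. These sets are light and $2\cdot63+3\cdot36\le250$, so (1) applies. Finally, the union in (2) is $R(D_1)\cup R(D_2)$ for the two halves $D_1,D_2$ of $[m]$, and it is light by (1). This proves (2).

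\medskip
\noindent(3) \emph{Let\/ $\lambda$ be as in {\rm (2)}. For every row\/ $r$ between guards of level\/ $\lambda$, the set\/ $\langle r\rangle$ is light and\/ $\delta(\langle r\rangle)\le39$. Also, a side of a guard of level\/ $\lambda$ is light if its ports have no neighbors outside the guard.}
\medskip

Let $r$ join $\Gamma$ to $\Gamma'$. Apply (2) to $\Gamma^+$ and $(\Gamma')^-$, where $Z_j$ consists of their $j$th ports, $r_j^0$ and $r_j^1$. These sets are light by (1). Apart from inner edges, the edges of $J$ leaving $Z(D)$ are spokes at a single hub or come from a single clause $C_i$. So there are at most three of them. This also gives $\delta(\langle r\rangle)\le18+18+3$. For the second statement, apply (2) with $Z_j$ consisting of the $j$th port alone. This proves (3).

\medskip
\noindent(4) \emph{Every cable of positive level has a light interior.}
\medskip

Let $K$ have level $\lambda\ge1$, and let $m=2^\lambda$. By induction on $\lambda$, we may use (2) and (3) at this level. Fix a stage $i$ of $K$.

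Apply (2) to the sides $M_{i-1}^+$, $X^-$ and $Y_0^-$. Let $Z_j$ consist of their $j$th ports, the triangle of the $j$th clause in (a) if $j\ne i$, the vertices $u_j^0$ and $u_j^1$, and the set $\langle y_j\rangle$. It is light by (1) and (3). For an interval $D=\{a,\dots,b\}$, the set $Z(D)$ contains all of $Y_a,\dots,Y_{b-1}$, and it contains both ends of every spoke at $u_a^1,\dots,u_b^1$. So, apart from inner edges, every edge of $J$ leaving $Z(D)$ is in the cut of $Y_{a-1}$ or of $Y_b$. Thus (2) gives a light set $S_i$. The edges of $J$ leaving $S_i$ are in the cuts of $M_{i-1}$, $X$ and $Y_m$, so $\delta(S_i)\le54$.

Next apply (2) to the sides $(X')^+$, $Y_{2m}^+$ and $M_i^-$. Let $Z_j$ consist of their $j$th ports, the vertices $u_{m+j}^0$ and $u_{m+j}^1$, and the set $\langle y_{m+j}\rangle$. The hypotheses hold for the same reasons, and we obtain a light set $S_i'$. The edges of $J$ leaving it are in the cuts of $X'$, $Y_m$ and $M_i$, so $\delta(S_i')\le54$. By (1) and (3), the set
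\[
T_i=S_i\cup S_i'\cup\langle x\rangle\cup\{f^0,f^1\}
\]
is light. It consists of $M_{i-1}^+$, all of stage $i$, and $M_i^-$. In particular $\delta(T_i)\le37$.

Now apply (2) to the single side $E^-$, where $Z_j$ consists of $T_j$ and the $j$th input port of $E$. These sets are light by (1). Apart from inner edges, every edge of $J$ leaving $Z(\{a,\dots,b\})$ is in the cut of $M_{a-1}$ or of $M_b$. Hence $T=T_1\cup\dots\cup T_m\cup E^-$ is light, and $\delta(T)\le54$. The side $M_m^+$ is light by (3), and $\delta(M_m^+)\le18$. So $\Int(K)=T\cup M_m^+$ is light by (1). This proves (4).

\medskip
By (4), statement (3) holds at level $\ell$. Let $A_0=\Gamma_0^-$. For $i\in[s]$, let $A_i$ be the union of $A_{i-1}$, $\langle r_i\rangle$, and the triangle of $C_i$ if there is one. Every edge of $J$ leaving $A_i$ is in the cut of $\Gamma_i$. By (1), (3) and induction on $i$, each $A_i$ is light. Then $A_s\cup\Gamma_s^+=V(B)$ is light as well, a contradiction.
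\end{proof}

\begin{corollary}\label{subcubicG}
Every subcubic induced subgraph\/ $H$ of\/ $G$ has treewidth at most\/ $500$.
\end{corollary}

\begin{proof}
The graph $J(H)$ is faithful and subcubic, and $H$ is obtained from a subdivision of $J(H)$ by repeatedly adding vertices of degree at most one. So $\tw(H)\le\max\{\tw(J(H)),2\}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{nowall}]
By \cite[Lemma 3.6]{AAKST}, there exists $h_0$ such that every graph with a $W_{h_0\times h_0}$ induced minor has an induced subgraph that is a subdivision of $W_{501\times501}$ or the line graph of one. For $G$, the first outcome contradicts Corollary~\ref{subcubicG}. The second is impossible because $G$ has no triangle.
\end{proof}

\section{No large complete bipartite graph}

\begin{lemma}\label{nobiclique}
There is an absolute constant\/ $r_0$ such that\/ $K_{r_0,r_0}$ is not an induced minor of\/ $G$.
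\end{lemma}

Chudnovsky, Hajebi and Spirkl \cite{TW16} proved that a graph with a sufficiently large complete bipartite induced minor has either a large wall as an induced minor or a large \emph{constellation}. The latter is a large stable set together with many pairwise anticomplete paths disjoint from it, such that each vertex of the stable set has a neighbor in each path. Keeping two vertices of the stable set gives the following.

\begin{lemma}[\cite{TW16}]\label{constellation}
For all\/ $h,w\in\poi$ there exists\/ $r\in\poi$ such that every graph with a\/ $K_{r,r}$ induced minor has a\/ $W_{h\times h}$ induced minor or an induced wide theta of width\/ $w$.
\end{lemma}

Lemma~\ref{nobiclique} thus follows from Lemma~\ref{nowall} and the next statement.

\begin{lemma}
Every induced wide theta in\/ $G$ has width at most\/ $38$.
\end{lemma}

\begin{proof}
Let $H$ be an induced wide theta of width $w\ge4$, with ends $a$ and $b$. By Lemma~\ref{props}, both ends are hubs. We may assume that the level $\lambda$ of $a$ is at most that of $b$. The faithful graph $J=J(H)$ contains $w$ edge-disjoint paths from $a$ to $b$, and its other vertices have degree two.

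The spokes at $a$ go to a row $r$ that joins two guards $\Gamma$ and $\Gamma'$ of level $\lambda$. All hubs in these guards have level less than $\lambda$, so neither guard contains $a$ or $b$. Hence Lemma~\ref{cut} applies to their four cables. The set $\langle r\rangle\cup\{a\}$ contains $a$ and not $b$. An edge of $J$ leaving it is in the cut of $\Gamma$, in the cut of $\Gamma'$, or is one of the at most two edges at $a$ that are not spokes. So $w\le18+18+2$.
\end{proof}

\section{No outerstring subgraph of large treewidth}

\begin{lemma}\label{outerstring}
There is an absolute constant\/ $L$ such that every outerstring induced subgraph of\/ $G$ has treewidth at most\/ $L$.
\end{lemma}

As in \cite{CFHSW}, we find a theta with distant ends. We use three known results.
\begin{enumerate}[{\rm (A)}]
\item For all $c,h\in\poi$, every graph of sufficiently large treewidth has two vertices joined by $c$ internally disjoint paths, or an induced subgraph that is a subdivision of $W_{h\times h}$ or the line graph of one \cite{TW7}.
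\item In a triangle-free graph, let $\{v_1,v_2,v_3\}$ be a stable set, and let $D$ be a connected vertex set, disjoint from it, in which each $v_i$ has exactly one neighbor. Then some subset of $D\cup\{v_1,v_2,v_3\}$ induces a subdivision of $K_{1,3}$ with leaves $v_1,v_2,v_3$. This is a special case of \cite[Lemma 5.8]{CFHSW}.
\item A theta whose ends are at distance at least four is not an outerstring graph \cite[Lemma 5.6]{CFHSW}.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{outerstring}]
Let $H$ be an induced subgraph of $G$ whose treewidth is large enough for (A) with $c=5$ and $h=501$. As in the proof of Lemma~\ref{nowall}, the outcomes involving walls are impossible. So $H$ has two vertices $a,b$ joined by five internally disjoint paths, each of which we may take to be induced. Both $a$ and $b$ are hubs. Hence three of the paths begin with spokes $av_1$, $av_2$ and $av_3$.

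Let $D$ be the set of vertices of these three paths other than $a,v_1,v_2,v_3$. It is connected, as $b\in D$, and it contains no neighbor of $a$. The neighbors of $v_i$ other than $a$ are subdividing vertices, which have degree two in $G$. So one of our paths can contain such a neighbor only if it contains $v_i$. Thus $\{v_1,v_2,v_3\}$ is stable, and each $v_i$ has exactly one neighbor in $D$.

Adding $a$ to the tree given by (B), we obtain an induced theta in $H$ with ends $a$ and some $a'\in D$. The vertex $a'$ has degree at least three, so it is in $V(B)$, and it is not adjacent to $a$ in $G$. By Lemma~\ref{props}(ii), its distance from $a$ is more than $2g\ge4$. By (C), $H$ is not an outerstring graph.
\end{proof}

\section{Completing the proofs}

Throughout, we may assume that $g\ge2$.

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $\varphi$ has at least one clause, and that each clause has three distinct variables. For each variable $z$, introduce a new variable $z'$ and replace every positive occurrence of $z$ by $\neg z'$. Then place the clauses $z\vee z'$ at the start. The resulting formula $\psi$ is sorted. A satisfying assignment of $\varphi$ extends to one of $\psi$ by setting $z'=\neg z$. Conversely, a satisfying assignment of $\psi$ satisfies $\varphi$, because $\neg z'$ implies $z$.

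Add unused variables so that their number is $2^\ell$, where $\ell=O(\log N)$. Let $G$ be given by Construction~\ref{whole}, and let $k=k_0+ge$. By Lemma~\ref{props}(iv), $G$ has $2^{O(\log^2N)}$ vertices, and it can be built in time polynomial in its size. Statement (i) is Lemma~\ref{alpha}. Statement (ii) holds with $t_0=\max\{h_0,r_0\}$ by Lemmas~\ref{nowall} and~\ref{nobiclique}. Statements (iii) and (iv) follow from Lemma~\ref{props}, and (v) is Lemma~\ref{outerstring}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $t\ge\max\{t_0,3\}$. With $g=4$, the graphs of Theorem~\ref{main} are in $\cC_t^*$, and their number $n$ of vertices satisfies $\log n=O(\log^2N)$. So a running time that is quasi-polynomial in $n$ is quasi-polynomial in $N$, and a running time of $2^{2^{o(\sqrt{\log n})}}$ is $2^{N^{o(1)}}$. This proves (i) and the first part of (ii).

\textsc{Stable Set} is solvable in time $2^{O(\tw(G))}n^{O(1)}$ \cite{book}, which is $2^{n^{o(1)}}$ on $\cC_t^*$ by Theorem~\ref{subpoly}. A polynomial reduction from $3$-\textsc{Sat} would therefore solve $3$-\textsc{Sat} in time $2^{N^{o(1)}}$.
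\end{proof}

\begin{proof}[Proof of Theorem~\ref{xc}]
Fiorini, Massar, Pokutta, Tiwary and de Wolf \cite{FMPTW} constructed, for arbitrarily large $\nu$, graphs $F$ on $\nu$ vertices such that $\STAB(F)$ has extension complexity $2^{\Omega(\sqrt\nu)}$. Adding isolated vertices, we may assume that $V(F)=[\nu]$ and $\nu=2^\ell$. Let $\psi$ consist of the clauses $\neg z_i\vee\neg z_j$ for $ij\in E(F)$, and apply Construction~\ref{whole}. The graph $G$ satisfies (ii)--(v) as above, and it has $n\le2^{O(\log^2\nu)}$ vertices. Thus $\nu\ge2^{\Omega(\sqrt{\log n})}$. Extension complexity does not increase when passing to a face or a projection, so it suffices to obtain $\STAB(F)$ from $\STAB(G)$ by these operations.

A stable set of $G$ contains at most $g$ of the $2g$ vertices subdividing an edge of $B$. Requiring equality for every subdivided edge defines a face of $\STAB(G)$. Equality can be attained for an edge exactly when its two ends are not both chosen. So this face projects onto $\STAB(B)$. Next, the stable sets of size $k_0$ span a face of $\STAB(B)$. By Lemma~\ref{project} and the proof of Lemma~\ref{alpha}, its projection to the coordinates $r_{1,1}^1,\dots,r_{1,\nu}^1$ is $\STAB(F)$.
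\end{proof}

\end{document}
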